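\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Cl}{Cl}

\title[Birational super-rigidity and small alpha invariants]{Birationally super-rigid Fano varieties with small alpha invariants in every dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

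\begin{document}

\begin{abstract}
In every dimension $n\geqslant 4$ we construct a K-unstable birationally super-rigid Fano variety and compute its $\alpha$-invariant. It equals $\frac{5}{27}$ for $n=4$ and decays doubly exponentially with $n$. In every dimension $n\geqslant 6$ we also construct a locally factorial birationally super-rigid double cover of $\PP^n$ with $\alpha$-invariant $\frac{2}{n}$. This shows that a lower bound of Stibitz and Zhuang has the correct order of magnitude.
\end{abstract}

\maketitle

\tableofcontents

We work over the field $\C$.

\section{Introduction}
\label{section:intro}

A Fano variety $X$ with terminal singularities and $\mathrm{rk}\,\Cl(X)=1$ is \emph{birationally super-rigid} if every birational map from $X$ to a Mori fibre space is an isomorphism. This means that mobile linear systems on $X$ are only mildly singular. The singularities of arbitrary divisors are measured by
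$$
\alpha(X)=\inf\big\{\lct(X,\Delta)\ \big|\ \Delta\ \text{is an effective $\Q$-divisor with}\ \Delta\sim_{\Q}-K_X\big\},
$$
which is closely tied to K-stability. Building on work of Odaka and Okada on Fano manifolds \cite{OO}, Kim, Okada and Won proposed the following.

\begin{conjecture}[{\cite[Conjecture~1.9]{KOW}}]
\label{conjecture:KOW}
Birationally rigid Fano varieties, and in particular birationally super-rigid ones, are K-stable.
\end{conjecture}

This holds for all well-formed quasi-smooth weighted complete intersections of dimension three \cite{Okada}. In arbitrary dimension, Stibitz and Zhuang proved

\begin{theorem}[{\cite[Theorems~1.2 and~1.6]{SZ}}]
\label{theorem:SZ}
Let $X$ be a birationally super-rigid Fano variety of dimension $n\geqslant 3$.
\begin{enumerate}
\item If $\alpha(X)>\frac12$, then $X$ is K-stable.
\item If $-K_X$ generates $\Cl(X)$ and $|-K_X|$ is base point free, then $\alpha(X)\geqslant\frac{1}{n+1}$.
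\end{enumerate}
\end{theorem}

They asked whether the hypothesis of (1) always holds \cite[Question~1.5]{SZ}; see also the survey \cite{DGO}. More generally, one can ask

\begin{question}
\label{question:alpha}
How small can the $\alpha$-invariant of an $n$-dimensional birationally super-rigid Fano variety be?
\end{question}

Cheltsov, Sarikyan and Zhuang gave singular birationally super-rigid examples of growing dimension whose $\alpha$-invariants tend to $\frac12$ \cite[Theorem~1.4]{CSZ}. They also showed that the equivariant invariant $\alpha_G(X)$ of a smooth $G$-birationally super-rigid Fano variety can be arbitrarily small, where the finite group $G$ and the dimension are large \cite[Theorem~1.8]{CSZ}. Our first result shows that, with terminal singularities, no group is needed, the decay can be doubly exponential, and K-stability fails from dimension four on.

Let $s_1=2$, $s_2=3$, $s_3=7$, $s_4=43,\ldots$ be Sylvester's sequence, defined by $s_{i+1}=s_1\cdots s_i+1$.

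\begin{theorem}
\label{theorem:main}
Let $n\geqslant 4$ and $q=s_{n-1}-2$. There is an $n$-dimensional birationally super-rigid Fano variety $X$ such that
$$
\alpha(X)=\frac{2q}{(q+1)(2q-1)}<\frac1q\leqslant\min\Big\{\frac{1}{n+1},\,2^{-2^{n-3}}\Big\}.
$$
The variety $X$ is not K-semistable. Thus Conjecture~\ref{conjecture:KOW} fails in every dimension $n\geqslant 4$.
\end{theorem}

\begin{example}
For $n=4$, the variety $X$ is the hypersurface in $\PP(1,5,44,54,297,198)$ given by
$$
z_1^2+z_2^3+c_1v^{11}+c_2y^{22}u^{11}+c_3x^2u^{11}v^2+c_4y^{110}u+c_5x^{594}=0,
$$
where the coordinates are $x,y,u,v,z_1,z_2$ and the $c_i$ are general. It has $\alpha(X)=\frac{5}{27}$. For $n=5$ we get $\alpha(X)=\frac{41}{1701}$.
\end{example}

These varieties have Fano index $q$ and are not locally factorial. Our second result shows that neither feature is needed to make the $\alpha$-invariant tend to zero.

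\begin{theorem}
\label{theorem:double}
Let $n\geqslant 6$. There is a double cover $\pi\colon X\to\PP^n$ such that $X$ is a locally factorial birationally super-rigid Fano variety, $\Cl(X)$ is generated by $-K_X\sim\pi^*\mathcal{O}_{\PP^n}(1)$, and
$$
\alpha(X)=\frac{2}{n}.
$$
\end{theorem}

Hence, for $n\geqslant 6$, the optimal bound in Theorem~\ref{theorem:SZ}(2) lies between $\frac{1}{n+1}$ and $\frac2n$. All our examples are singular, and we do not decide Conjecture~\ref{conjecture:KOW} for threefolds or for smooth varieties.

The use of Sylvester's sequence to build extreme weighted hypersurfaces follows \cite{ETW}. That a section of low degree obstructs K-semistability goes back to the Lichnerowicz obstruction of \cite{GMSY}. The main work here is to prove super-rigidity at singular points that are not quotient singularities. We do this by estimating each divisorial valuation directly.

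Section~\ref{section:preliminary} collects the tools. Theorems~\ref{theorem:main} and~\ref{theorem:double} are proved in Sections~\ref{section:main} and~\ref{section:double}, which are independent of each other.

\section{Preliminary results}
\label{section:preliminary}

We write $A_X(E)$ for the log discrepancy of a prime divisor $E$ over $X$.

\begin{lemma}
\label{lemma:NF}
Let $X$ be a normal projective variety such that $\mathrm{rk}\,\Cl(X)=1$ and $-K_X$ is ample. Suppose that
$$
\lambda\ord_E(\M)\leqslant A_X(E)-1
$$
for every exceptional divisor $E$ over $X$ and every mobile linear system $\M$ with $\lambda\M\sim_{\Q}-K_X$. Then $X$ is terminal and birationally super-rigid.
\end{lemma}

\begin{proof}
Given $E$, choose $\M$ whose base locus contains the center of $E$. This gives $A_X(E)>1$, so $X$ is terminal. The rest is the Noether--Fano criterion, see \cite[Theorem~2.3]{SZ}.
\end{proof}

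We will use \emph{Grothendieck's theorem} \cite[XI, Corollaire~3.14]{SGA2} in the following form: a positively graded hypersurface ring whose singular locus has codimension at least $4$ is factorial.

We will also use \emph{inversion of adjunction} \cite{Kawakita}. Let $S$ be a normal prime divisor on a smooth variety $V$, and let $\Delta$ be an effective $\Q$-divisor whose support does not contain $S$. Then $(V,S+\Delta)$ is log canonical near $S$ if and only if $(S,\Delta|_S)$ is log canonical. Applied to a weighted blow up of $V=\A^{n+1}$, this gives

\begin{lemma}
\label{lemma:weights}
Let $S=\{F=0\}\subset\A^{n+1}$ be a normal hypersurface other than $\{x_0=0\}$. Give the coordinates $x_0,\ldots,x_n$ non-negative rational weights $w_0,\ldots,w_n$ such that all monomials of $F$ have weight at least $w>0$. If $(S,c\{x_0=0\})$ is log canonical, then $cw_0\leqslant w_0+\cdots+w_n-w$.
\end{lemma}

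The next lemma is a form of the classical device of bounding an order of vanishing by differentiating.

\begin{lemma}
\label{lemma:derivation}
Let $E$ be a prime divisor over an $n$-dimensional variety $X$, and let $t_1,\ldots,t_n\in\C(X)$ be algebraically independent. Put
$$
\Omega=\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_n}{t_n},\qquad \lambda=\ord_E(\Omega)+1.
$$
Then $\lambda\geqslant 0$. Let $P$ be a polynomial of total degree at most $r$ in $t_k,\ldots,t_n$ with coefficients in $\C[t_1,\ldots,t_{k-1}]$, and let $P'$ be one of its terms. Then
$$
\ord_E(P)\leqslant\ord_E(P')+r\lambda.
$$
\end{lemma}

\begin{proof}
A wedge product of logarithmic differentials has at most a simple pole along $E$, so $\lambda\geqslant 0$. Consider the derivations $\partial_i=t_i\frac{\partial}{\partial t_i}$ of $\C(X)$. Replacing $t_i$ by a non-zero function $\varphi$ in $\Omega$ gives the form $\frac{\partial_i\varphi}{\varphi}\Omega$, which again has at most a simple pole. Therefore
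$$
\ord_E(\partial_i\varphi)\geqslant\ord_E(\varphi)-\lambda.
$$
We may assume that $r$ is an integer. If $P'$ has exponents $m_k,\ldots,m_n$, then
$$
P'=\binom{r-\partial_k-\cdots-\partial_n}{r-m_k-\cdots-m_n}\prod_{i=k}^n\binom{\partial_i}{m_i}\,P.
$$
The operator on the right is a polynomial of degree $r$ in the $\partial_i$ with constant coefficients, and the inequality follows.
\end{proof}

Our last lemma is the argument used for smooth double spaces by Pukhlikov \cite{Pukhlikov} and by Cheltsov, Park and Won \cite{CPW}. We need it for double covers that may be non-normal.

\begin{lemma}
\label{lemma:double}
Let $Y=\{z^2=B\}\subset\PP(1^{n+1},n)$ be an integral hypersurface, let $\pi\colon Y\to\PP^n$ be the double cover, and let $H=\pi^*\mathcal{O}_{\PP^n}(1)$. Let $P$ be a smooth point of $Y$. Suppose that the pull-back $T$ of every hyperplane through $\pi(P)$ is integral and that $(Y,T)$ is log canonical at $P$. Then $(Y,\frac1NM)$ is log canonical at $P$ for every $M\in|NH|$.
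\end{lemma}

\begin{proof}
The divisors $T$ have finitely many common points. Hence every effective cycle $Z$ of pure dimension on $Y$ satisfies
\begin{equation}
\label{equation:mult-degree}
\mult_P(Z)\leqslant\deg(Z)=H^{\dim Z}\cdot Z.
\end{equation}
By convexity, it is enough to show that $(Y,\Delta)$ is log canonical at $P$ when $\Delta=\frac{2}{\deg(G)}G$ for a prime divisor $G$ through $P$. We may assume that $G$ is not one of the divisors $T$. Then $\deg(G)\geqslant 2$, since $G$ does not map to a hyperplane, and \eqref{equation:mult-degree} gives $\mult_P(\Delta\cdot T)\leqslant 2$ for every $T$.

If $\pi$ is ramified at $P$, then some $T$ is singular at $P$. So $\mult_P(\Delta)\leqslant 1$, and we are done.

Suppose that $\pi$ is \'etale at $P$ and that $(Y,\Delta)$ is not log canonical at $P$. The pair is log canonical in codimension one near $P$. By \cite[Proposition~3]{Pukhlikov}, the exceptional divisor of the blow up of $P$ then contains a hyperplane $\Theta$ such that
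$$
\mult_P(\Delta)+\mult_\Theta(\widetilde\Delta)>2,
$$
where $\widetilde\Delta$ is the strict transform. Taking $T$ whose tangent hyperplane at $P$ is given by $\Theta$, we get $\mult_P(\Delta\cdot T)>2$, a contradiction.
\end{proof}

\section{The proof of Theorem~\ref{theorem:main}}
\label{section:main}

Fix $n\geqslant 4$ and $q=s_{n-1}-2\geqslant 5$. Put
$$
e=q+1=s_1\cdots s_{n-2},\qquad p=2q+1,\qquad a=p(q-1),\qquad b=e(2q-1),\qquad d=pb.
$$
In this section the index $i$ runs from $1$ to $n-2$. The numbers $s_1,\ldots,s_{n-2}$ and $p=2e-1$ are pairwise coprime, and
\begin{equation}
\label{equation:numbers}
\sum_i\frac1{s_i}=1-\frac1e,\qquad 1+a+b=\frac de=4q^2-1,\qquad 8q\leqslant a<b<\frac{d}{s_i}.
\end{equation}
Let $x,y,u,v,z_i$ be coordinates of degrees $1,q,a,b,\frac{d}{s_i}$. Let $X$ be the hypersurface of degree $d$ in the corresponding weighted projective space defined by
$$
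F=\sum_i z_i^{s_i}+c_1v^p+c_2y^{2p}u^p+c_3x^2u^pv^2+c_4y^{2pq}u+c_5x^d,
$$
where $c_1,\ldots,c_5$ are general. The coefficients of the $z_i^{s_i}$ can be changed by rescaling the $z_i$, so Bertini's theorem gives:
\begin{itemize}
\item[$(\star)$] every sum of two or more terms of $F$ has smooth zero scheme in the torus $(\C^*)^{n+2}$.
\end{itemize}

Let $R$ be the homogeneous coordinate ring of $X$, let $D=\{x=0\}\subset X$, and let $O_u\in X$ be the point where only $u$ is non-zero. Setting $x=1$ identifies $X\setminus D$ with a hypersurface in $\A^{n+1}$. Let $\omega$ be the residue of $dy\wedge du\wedge dv\wedge dz_1\wedge\cdots\wedge dz_{n-2}/F$ on it.

\begin{lemma}
\label{lemma:basic}
Both $X$ and $D$ are quasi-smooth away from $O_u$. The ring $R$ is factorial, $\Cl(X)=\Z[D]$, and $\mathrm{div}(\omega)=-qD$.
\end{lemma}

\begin{proof}
At a singular point of either affine cone, all $z_i$ vanish. By Bertini's theorem, also $x=v=yu=0$ there. The term $y^{2pq}u$ excludes points with $y\ne0$. So both cones are smooth off the $u$-axis, which has codimension $n\geqslant 4$ in the cone over $X$. By Grothendieck's theorem, $R$ is factorial.

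The element $x$ is prime, and $\C^*$ acts freely on the cone in codimension one because $\gcd(q,a)=1$. Hence $\Cl(X)=\Z[D]$ and the adjunction formula applies. The weights add up to $d+q$ by \eqref{equation:numbers}, so $K_X\sim-qD$. Finally, $\omega$ has no zeros or poles on the smooth variety $X\setminus D$.
\end{proof}

Let $E$ be a prime divisor over $X$. For a homogeneous $f\in R$ of degree $N$, we call
$$
\nu(f)=\ord_E\big(f/x^N\big)
$$
the \emph{value} of $f$. In particular $\nu(x)=0$. By Lemma~\ref{lemma:basic},
\begin{equation}
\label{equation:translate}
\ord_E\{f=0\}=\nu(f)+N\ord_E(D),\qquad A_X(E)-1=\ord_E(\omega)+q\ord_E(D).
\end{equation}
A mobile linear system has a member that does not contain a given prime divisor. So, by Lemma~\ref{lemma:NF}, the following result implies that $X$ is terminal and birationally super-rigid.

\begin{proposition}
\label{proposition:key}
Suppose that $E$ is exceptional. Then there is an element $\xi$, equal to $x$ or to $y-\lambda x^q$ with $\lambda\in\C$, such that
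$$
q\,\nu(f)\leqslant N\ord_E(\omega)
$$
for every homogeneous $f\in R$ of degree $N$ that is not divisible by $\xi$.
\end{proposition}

We first introduce some notation, which makes sense for any $E$. Let $\nu_y,\nu_u,\nu_v,\nu_i$ be the values of $y,u,v,z_i$. Let $-m$ be the smallest value of a term of $F$, and let $F_E$ be the sum of the terms of this value. Then $m\geqslant0$, and $F_E$ has at least two terms. Put
\begin{align*}
\theta_i&=s_i\nu_i+m\geqslant 0, & \ell&=\ord_E(\omega)+1-\nu_y-\nu_u-\nu_v-\sum_i\nu_i-m,\\
\rho&=\nu_u+\nu_v+\frac me, & \sigma&=\frac{\min\{\nu_y,0\}}{q}.
\end{align*}
The proof splits according to the integer $h=\ord_E(\omega)+1-q\sigma$. This is the log discrepancy of $E$ with respect to the anticanonical pencil spanned by $x^q$ and $y$. By \eqref{equation:numbers},
\begin{equation}
\label{equation:h}
h=\ell+\max\{\nu_y,0\}+\rho+\sum_i\frac{\theta_i}{s_i}.
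\end{equation}

The next lemma expresses the familiar fact that discrepancies of a Newton non-degenerate hypersurface are governed by monomial valuations (cf.~\cite{Ambro}).

\begin{lemma}
\label{lemma:ell}
One has $\ell\geqslant0$. For the functions $y,u,v,z_2,\ldots,z_{n-2}$ on $X\setminus D$, the number $\lambda$ of Lemma~\ref{lemma:derivation} equals $\ell+\theta_1$.

If $\ell=0$, then $F_E$ has an irreducible factor $\Phi$, not a coordinate, with the following property: if all monomials of a homogeneous polynomial $P$ have value $c$, then $\nu(P)>c$ if and only if $\Phi$ divides $P$.
\end{lemma}

\begin{proof}
Set $x=1$. For an affine coordinate $t$, let $\Omega_t$ be the wedge product of the logarithmic differentials of the other $n$ coordinates. Then
$$
\omega=\pm\frac{yuvz_1\cdots z_{n-2}}{t\,\partial F/\partial t}\,\Omega_t,
\qquad\text{so}\qquad
\ord_E(\Omega_t)+1=\ell+m+\nu\Big(t\frac{\partial F}{\partial t}\Big).
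$$
For $t=z_1$ this equals $\ell+\theta_1$.

Choose a local equation $\varpi$ of $E$, and let $\bar t\in\C(E)^*$ be the restriction of $t/\varpi^{\nu(t)}$ to $E$. The elements $\bar t$ form a zero of $F_E$ in the torus. By $(\star)$, there is a coordinate $t_0$ such that $t_0\,\partial F_E/\partial t_0$ does not vanish there. So $\ell=\ord_E(\Omega_{t_0})+1\geqslant0$.

Suppose that $\ell=0$. Let $\mathfrak p$ be the kernel of the homomorphism
$$
\C[y,u,v,z_1,\ldots,z_{n-2}]\to\C(E)[\varpi^{\pm1}],\qquad t\mapsto\bar t\,\varpi^{\nu(t)}.
$$
It is a prime ideal, graded by value, that contains $F_E$ and no coordinate. For $P$ as in the statement, $\nu(P)>c$ if and only if $P\in\mathfrak p$. By Lemma~\ref{lemma:derivation}, the ideal $\mathfrak p$ contains no non-zero polynomial in the coordinates other than $t_0$. Thus it has height one, and is generated by an irreducible factor of $F_E$.
\end{proof}

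\begin{lemma}
\label{lemma:rho}
One has $\rho\geqslant0$, and $\rho>0$ if $m>0$. Moreover,
$$
\kappa:=\max\Big\{\sigma,\frac{\nu_u}{a},\frac{\nu_v}{b},-\frac md\Big\}\leqslant\sigma+\frac{\rho}{2q}.
$$
\end{lemma}

\begin{proof}
For a coordinate $t$, put $w_t=\nu(t)+\frac md\deg(t)$. Then $w_x=\frac md\geqslant 0$ and $\rho=w_x+w_u+w_v$. The terms $v^p$, $x^2u^pv^2$ and $y^{2pq}u$ give
$$
w_v\geqslant0,\qquad 2w_x+pw_u+2w_v\geqslant0,\qquad 2pq\,w_y+w_u\geqslant0.
$$
Hence $\rho\geqslant(1-\frac2p)(w_x+w_v)$, which proves the first assertion. We also get $w_u\leqslant\rho$, $w_v\leqslant2\rho$ and
$$
q\Big(\sigma+\frac md\Big)=\min\{w_y,qw_x\}\geqslant-\frac{\rho}{2pq}.
$$
Since $b>a\geqslant8q$, both $q(\frac{\nu_u}{a}-\sigma)$ and $q(\frac{\nu_v}{b}-\sigma)$ are at most $\frac\rho4+\frac{\rho}{2pq}\leqslant\frac\rho2$. Finally, $-\frac md\leqslant\frac{\nu_v}{b}$ because $w_v\geqslant 0$.
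\end{proof}

\begin{lemma}
\label{lemma:h-large}
Proposition~\ref{proposition:key} holds if $h\geqslant2$.
\end{lemma}

\begin{proof}
If $\nu_y<0$, let $\xi=x$. If $\nu_y\geqslant 0$, there is $\lambda\in\C$ such that every polynomial in $y/x^q$ that does not vanish at $\lambda$ has order $0$ along $E$. In this case let $\xi=y-\lambda x^q$.

Set $x=1$, and regard $S=\C[y][u,v,z_2,\ldots,z_{n-2}]$ as a polynomial ring over $\C[y]$. Let $\nu_0$ be the Gauss valuation on $S$ that agrees with $\ord_E$ on $\C[y]$ and satisfies
$$
\nu_0(u)=\nu_u,\qquad\nu_0(v)=\nu_v,\qquad\nu_0(z_i)=-\frac{m}{s_i}.
$$
Thus $\nu_0$ of a polynomial is the minimum of $\nu_0$ over its terms, and $\nu_0\leqslant\ord_E$ on $S$. Write $F=z_1^2+G$ and $f=f_0+z_1f_1$ with $G,f_0,f_1\in S$, and put
$$
\gamma=\min\Big\{\nu_0(f_0),\ \nu_0(f_1)-\frac m2\Big\}.
$$

We claim that $\gamma\leqslant N\kappa$. If $\nu_y<0$, then, as $x\nmid f$, the polynomial $f_0+z_1f_1$ has a monomial of weighted degree exactly $N$. The order along $E$ of a polynomial in $y$ is that of its leading term, so the claim follows. If $\nu_y\geqslant0$, then, as $\xi\nmid f$, some coefficient of $f_0$ or $f_1$ has order $0$. The claim again follows, since now $\kappa\geqslant 0$.

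Consider the norm
$$
P=(f_0+z_1f_1)(f_0-z_1f_1)=f_0^2+Gf_1^2\in S.
$$
We have $\nu_0(G)=-m$, and the initial form of $G$ has degree $3$ in $z_2$. The initial forms of $f_0^2$ and $Gf_1^2$ therefore have degrees of different parity in $z_2$ and cannot cancel. So $\nu_0(P)=2\gamma$.

The total degree of $P$ in $u,v,z_2,\ldots,z_{n-2}$ is at most $\frac{2N}{a}$. Hence a term $P'$ of $P$ with $\nu_0(P')=2\gamma$ satisfies
$$
\ord_E(P')\leqslant2\gamma+\frac{2N}{a}\sum_{i\geqslant2}\frac{\theta_i}{s_i}.
$$
By Lemmas~\ref{lemma:derivation} and~\ref{lemma:ell}, we have $\ord_E(P)\leqslant\ord_E(P')+\frac{2N}{a}(\ell+\theta_1)$. Since $\ord_E(f_0-z_1f_1)\geqslant\gamma$, we obtain
$$
\nu(f)\leqslant\gamma+\frac{4N}{a}\Big(\ell+\sum_i\frac{\theta_i}{s_i}\Big)\leqslant N\kappa+\frac{N}{2q}(h-\rho)\leqslant N\sigma+\frac{Nh}{2q},
$$
using \eqref{equation:numbers}, \eqref{equation:h} and Lemma~\ref{lemma:rho}. As $\frac h2\leqslant h-1=\ord_E(\omega)-q\sigma$, we are done.
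\end{proof}

When $h\leqslant1$, the required inequality can be an equality, so we need to describe $\nu$ exactly.

\begin{lemma}
\label{lemma:h-small}
Suppose that $E$ is exceptional and $h\leqslant1$. Then $\ell=0$, $\ord_E(\omega)=q\sigma$, and $\nu(t)\leqslant\sigma\deg(t)$ for every coordinate $t\neq x$. Moreover, one of the following holds:
\begin{itemize}
\item[(A)] $F_E$ is irreducible;
\item[(B)] $F_E=v^2\Phi$ with $\Phi=c_1v^{p-2}+c_3x^2u^p$, all $\theta_i$ equal $1$, and $\nu(\Phi)\leqslant\sigma\deg(\Phi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $m=0$. Then $\nu_i$, $\nu_v$, $p\nu_u+2\nu_v$ and $2pq\nu_y+\nu_u$ are non-negative, and
$$
1\geqslant h\geqslant\nu_u+\nu_v\geqslant\Big(1-\frac2p\Big)\nu_v.
$$
These integers therefore satisfy $\nu_v\leqslant1$, then $0\leqslant\nu_u\leqslant1$, and then $\nu_y\geqslant0$. So $E$ has a center on the smooth variety $X\setminus D$, and its discrepancy is $h-1\leqslant0$. This is impossible for an exceptional divisor.

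Thus $m>0$, and $\rho+\sum_i\frac{\theta_i}{s_i}$ is a positive integer. By \eqref{equation:h},
\begin{equation}
\label{equation:crepant}
h=1,\qquad\ell=0,\qquad\nu_y\leqslant0,\qquad\rho+\sum_i\frac{\theta_i}{s_i}=1.
\end{equation}
In particular $\ord_E(\omega)=q\sigma$. Introduce the integers
$$
j=-\nu_y\geqslant0,\qquad k=\nu_u+(2q-1)j,\qquad l=\nu_v+pj,\qquad\varepsilon=e\rho\in\{1,\ldots,e\}.
$$
Then $\sigma=-\frac jq$ and $m=\varepsilon+4qej-e(k+l)$. Adding $m$ to the values of $v^p$, $y^{2p}u^p$, $x^2u^pv^2$ and $y^{2pq}u$, and using $p^2=4qe+1$, we get the non-negative integers
\begin{align*}
T_1&=\varepsilon-j-ek+ql, & T_2&=\varepsilon-j+qk-el,\\
T_3&=T_2+2l, & T_4&=\varepsilon+j-qk-el.
\end{align*}

\emph{Step 1: the values of the coordinates.} We have $\nu_y=\sigma\deg(y)$. Since $T_2+T_4=2\varepsilon-2el$, we have $l\leqslant1$.

If $l=1$, then $\varepsilon=e$, $j=qk$ and $T_1=p(1-k)$, so $k\in\{0,1\}$. As $m>0$, we get $k=1$. Then $\sigma=-1$, $m=d$, all $\theta_i$ vanish, and $\nu(t)=-\deg(t)$ for every coordinate $t\ne x$, as required.

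Now let $l\leqslant0$. If $k\geqslant1$, then $T_1\geqslant0$ forces $\varepsilon=e$, $k=1$ and $j=l=0$, which gives $m=0$. So $k\leqslant0$. Therefore
$$
\nu_u\leqslant-(2q-1)j\leqslant\sigma a,\qquad\nu_v\leqslant-pj\leqslant\sigma b,\qquad m>4qej.
$$
By \eqref{equation:crepant} we have $\theta_i<s_i$, so $s_i\nu_i<s_i-4qej$. Both sides are divisible by $s_i$, and hence $s_i\nu_i\leqslant-4qej\leqslant\sigma d$.

\emph{Step 2: the polynomial $F_E$.} It does not contain $x^d$, because $m>0$.

Suppose that some $\theta_i$ vanishes, so that $F_E=z_i^{s_i}+G$ with $G\ne0$. If $G$ is a single term, then one of its exponents is coprime to $s_i$. Otherwise $G$ has a zero in the torus, and so has a simple factor by $(\star)$. In both cases $G$ is not an $r$-th power for any prime $r$ dividing $s_i$. Thus (A) holds.

Suppose that all $\theta_i$ are positive. Then \eqref{equation:numbers} and \eqref{equation:crepant} give $\theta_i=1$ for all $i$, and $\varepsilon=1$. By Step~1 we have $k,l\leqslant0$, so $T_4>0$.

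If $T_2=0$, then $T_3\geqslant 0$ gives $l=0$. Then $j=1+qk\geqslant 0$, so $k=0$, $j=1$ and $T_1=T_3=0$. Hence
$$
F_E=c_1v^p+u^p\big(c_2y^{2p}+c_3x^2v^2\big).
$$
This is irreducible, since the expression in brackets is square-free and coprime to $v$. Thus (A) holds.

If $T_2>0$, then $T_1=T_3=0$, because $F_E$ has at least two terms. So $l\leqslant-1$ and $F_E=v^2\Phi$ with $\Phi$ as in (B). This $\Phi$ is irreducible, so it is the factor given by Lemma~\ref{lemma:ell}. Let $\Psi$ be the sum of the terms of $F$ of value $1-m$. It is monic of degree $2$ in $z_1$, so it is not divisible by $\Phi$. Therefore
\begin{equation}
\label{equation:Psi}
\nu(\Psi)=1-m<\nu\big(v^2\Phi+\Psi\big).
\end{equation}
Since $-m=p\nu_v$ and $\nu_v\leqslant-1-pj$, we conclude that
$$
\nu(\Phi)=(p-2)\nu_v+1\leqslant-(p-2)pj\leqslant\sigma(p-2)b=\sigma\deg(\Phi).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:key}]
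By Lemma~\ref{lemma:h-large}, we may assume that we are in the situation of Lemma~\ref{lemma:h-small}. We claim that $f$ is a linear combination of monomials of degree $N$ and of value at least $\nu(f)$. In case (A) these are monomials in the coordinates, and in case (B) they are monomials in the coordinates and $\Phi$.

The claim proves the proposition with $\xi=x$. Indeed, if $x\nmid f$, then one of these monomials does not involve $x$. Lemma~\ref{lemma:h-small} then gives $\nu(f)\leqslant N\sigma=\frac Nq\ord_E(\omega)$.

In case (A), choose a homogeneous polynomial representing $f$ for which the smallest value $c$ of a monomial is as large as possible. If $\nu(f)>c$, then by Lemma~\ref{lemma:ell} its part of value $c$ has the form $QF_E$. Subtracting $QF$ increases $c$, a contradiction.

In case (B), write
$$
f=\sum_r\Phi^r\big(P_r+z_1Q_r\big),
$$
where $P_r$ and $Q_r$ are homogeneous, do not involve $z_1$, and have degree less than $p-2$ in $v$. Let $c$ be the smallest value of a monomial in this expression. Let $\sum_{r\leqslant L}\Phi^r(\overline P_r+z_1\overline Q_r)$ be the part of value $c$, where the summand with $r=L$ is non-zero. All monomials of
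$$
W=\sum_{r\leqslant L}(-\Psi)^rv^{2(L-r)}\big(\overline P_r+z_1\overline Q_r\big)
$$
have value $c+2L\nu_v$. If $\nu(f)>c$, then $\nu(W)>c+2L\nu_v$ by \eqref{equation:Psi}, so $\Phi$ divides $W$ by Lemma~\ref{lemma:ell}. But the leading coefficient of $W$ as a polynomial in $z_1$ is $\pm\overline Q_L$ or $\pm\overline P_L$. It is non-zero of degree less than $p-2$ in $v$, so it is not divisible by $\Phi$. This contradiction proves the claim.
\end{proof}

It remains to compute the $\alpha$-invariant.

\begin{lemma}
\label{lemma:alpha}
One has $\alpha(X)=\frac{2q}{b}$.
\end{lemma}

\begin{proof}
Put $c=\frac{2q^2}{b}<1$. Then $1-c=\frac{q-1}{e(p-2)}$, which gives
\begin{equation}
\label{equation:c}
(1-c)\Big(\frac12-\frac1p\Big)+\frac{3}{2p}=\frac1e.
\end{equation}
We first show that $\lct(X,D)=c$. The hypersurface obtained by setting $u=1$ in $F$ is a cover of a neighbourhood of $O_u$, \'etale in codimension one. Apply Lemma~\ref{lemma:weights} to it, giving $x,y,v,z_i$ the weights $\frac12-\frac1p,\frac1{2p},\frac1p,\frac1{s_i}$ and taking $w=1$. By \eqref{equation:c}, this gives $\lct(X,D)\leqslant c$.

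For a divisor $E$ over $X$ and a coordinate $t$, put $o_t=\ord_E\{t=0\}\geqslant0$. By \eqref{equation:translate} and \eqref{equation:h},
\begin{equation}
\label{equation:A}
A_X(E)=o_y+\ell+\rho+\sum_i\frac{\theta_i}{s_i}.
\end{equation}
Away from $O_u$, the pair $(X,D)$ is log canonical by Lemma~\ref{lemma:basic}. Suppose that $E$ has center $O_u$, so that $o_u=0$, and put $\mu=d\,o_x-m$. Then $\rho=o_x+o_v-\frac\mu e$, and $\mu$ is at most each of $2(o_x+o_v)$, $p\,o_v$ and $2p\,o_y$. Hence
$$
A_X(E)-c\,o_x\geqslant(1-c)(o_x+o_v)+c\,o_v+o_y-\frac\mu e\geqslant\mu\Big(\frac{1-c}{2}+\frac cp+\frac1{2p}-\frac1e\Big)=0
$$
by \eqref{equation:c}. So $\lct(X,D)=c$, and $\lct(X,qD)=\frac{2q}{b}<\frac12$.

Next, let $S=\{y=\lambda x^q\}\sim-K_X$. Apply the first assertion of Lemma~\ref{lemma:derivation} to the functions $y-\lambda,u,v,z_2,\ldots,z_{n-2}$. By Lemma~\ref{lemma:ell}, this gives $\nu(y-\lambda x^q)\leqslant\nu_y+\ell+\theta_1$ for every $E$. By \eqref{equation:A},
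$$
\ord_E(S)\leqslant o_y+\ell+\theta_1\leqslant2A_X(E),
$$
so $\lct(X,S)\geqslant\frac12$.

Any other prime divisor $G$ is cut out by a prime element of $R$ of some degree $N\geqslant a>q$, and $(X,\frac qNG)$ is canonical by Proposition~\ref{proposition:key}. Since $\mathrm{rk}\,\Cl(X)=1$, every effective $\Q$-divisor $\Delta\sim_\Q-K_X$ is a convex combination of the divisors just considered. The lemma follows.
\end{proof}

We have $\frac{2q}{b}<\frac1q$. The inequalities $q\geqslant n+1$ and $q\geqslant2^{2^{n-3}}$ hold for $n=4$. They follow for all $n$, because passing from $n$ to $n+1$ replaces $q$ by $q^2+3q+1$. Finally, a K-semistable Fano variety of dimension $n$ has $\alpha$-invariant at least $\frac1{n+1}$ by \cite[Theorem~3.5]{FO}, so $X$ is not K-semistable. Theorem~\ref{theorem:main} is proved.

\section{The proof of Theorem~\ref{theorem:double}}
\label{section:double}

Fix $n\geqslant6$, and let $x,y_1,y_2,u_0,\ldots,u_{n-3}$ be coordinates on $\PP^n$. Put $f=y_1^{2n}+y_2^{2n}$, and let $g$ be a general form of degree $2n-2$ in $u_0,\ldots,u_{n-3}$. We count the zero polynomial as a square. We need the following properties of $g$:
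\begin{itemize}
\item[(i)] the hypersurface $\{g=0\}\subset\PP^{n-3}$ is smooth, and each tangent hyperplane section has multiplicity exactly $2$ at the point of tangency;
\item[(ii)] the restriction of $g$ to a linear subspace of codimension at most $2$ is never a square.
\end{itemize}
Both follow by counting parameters. Failure of the multiplicity condition in (i) at a given point imposes $\binom{n-3}{2}>n-4$ conditions. Failure of (ii) on a given subspace of codimension $2$ imposes at least $(n-1)(n-5)$ conditions, while such subspaces depend on $2n-8$ parameters.

Let
$$
X=\big\{z^2=x^2g+f+x^{2n}\big\}\subset\PP(1^{n+1},n).
$$
Let $\pi\colon X\to\PP^n$ be the double cover, $H=\pi^*\mathcal{O}_{\PP^n}(1)$ and $D=\{x=0\}\subset X$. The singular locus of $X$ is
$$
\Lambda=\{x=y_1=y_2=z=0\},
$$
which has codimension $3$. So $X$ is normal and $-K_X\sim H$.

\begin{lemma}
One has $\Cl(X)=\Z[H]$. In particular, $X$ is locally factorial.
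\end{lemma}

\begin{proof}
The divisor $D\sim H$ is prime, and $X\setminus D$ is the affine hypersurface $z^2=g+f+1$. The polynomial $z^2-g-f-t^{2n(n-1)}$ is weighted homogeneous with $t$ of weight $1$, and it has an isolated singularity. By Grothendieck's theorem, the ring it defines is factorial. The localization of this ring at $t$ is $\mathcal{O}(X\setminus D)[t^{\pm1}]$, so $\Cl(X\setminus D)=0$.
\end{proof}

\begin{lemma}
\label{lemma:square}
Let $\varphi$ be a form of degree $2n$ in $x,y_1,y_2$, and let $\Pi\subset\PP^n$ be a linear subspace of codimension at most $2$. If $x^2g+\varphi$ restricts to a square on $\Pi$, then $\Pi\subset\{x=0\}$.
\end{lemma}

\begin{proof}
Suppose not, and put $\Pi'=\Pi\cap\pi(\Lambda)$. The part of $(x^2g+\varphi)|_\Pi$ of lowest order along $\Pi'$ is $x^2\cdot g|_{\Pi'}$. It must be a square, which contradicts (ii).
\end{proof}

We first exclude non-canonical centers that meet the smooth locus.

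\begin{lemma}
\label{lemma:smooth-locus}
Let $\M\subset|NH|$ be a mobile linear system. Then $(X,\frac1N\M)$ is canonical on $X\setminus\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $Z\not\subset\Lambda$ is a non-canonical center, and let $M_1,M_2\in\M$ be general. The cycle $M_1\cdot M_2$ has degree $2N^2$. If $Z$ has codimension at least $3$, then $\mult_Z(M_1\cdot M_2)>4N^2$ by \cite[Corollary~3.4]{Corti}. This contradicts \eqref{equation:mult-degree}, which holds on any double cover of $\PP^n$.

So $Z$ has codimension $2$ and $\mult_Z(\M)>N$, which forces $\deg(Z)=1$. Then $\pi(Z)$ is a linear subspace on which $x^2g+f+x^{2n}$ is a square. By Lemma~\ref{lemma:square}, and since $f$ is not a square, $\pi(Z)=\{x=L=0\}$ for a linear form $L$ in $y_1,y_2$. The divisor $T=\{L=0\}\subset X$ is integral, with equation
$$
z^2=x^2g+x^{2n}+cy^{2n}
$$
for some $c\in\C$ and a suitable coordinate $y$. It is not contained in $M_1$.

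If $c=0$, then $\mult_Z(T)=2$, so $2\mult_Z(M_1)\leqslant\deg(M_1\cdot T)=2N$, a contradiction.

If $c\neq0$, then $T$ is smooth at the generic point of $Z$, where $x$ is a local equation of $Z$. Write the equation of $M_1|_T$ as $x^r(h_0+zh_1)$, where $h_0$ and $h_1$ do not involve $z$ and are not both divisible by $x$. Let $j$ be the order of $h_0+zh_1$ along $Z$.

Give $x$ and $z$ weight $n$, give $y$ weight $1$, and give the $u_i$ weight $0$. The smallest weight $\gamma$ of a monomial of $h_0+zh_1$ is at most $N-r$, since some monomial does not involve $x$. As $x^2g+cy^{2n}$ is not a square, the norm
$$
h_0^2-\big(x^2g+x^{2n}+cy^{2n}\big)h_1^2
$$
has a monomial of weight $2\gamma$. The norm is divisible by $x^j$, so $nj\leqslant2(N-r)$. Hence $\mult_Z(M_1)\leqslant r+j\leqslant N$, a contradiction.
\end{proof}

To treat centers in $\Lambda$, we will degenerate $X$ to one of the two double covers
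$$
Y_\varepsilon=\big\{z^2=x^2g+\varepsilon f\big\}\subset\PP(1^{n+1},n),\qquad\varepsilon\in\{0,1\}.
$$
Both are integral.

\begin{lemma}
\label{lemma:central-fibre}
Let $P\in Y_\varepsilon$ be a point where some $u_i$ is non-zero. Assume that $x\ne0$ at $P$ if $\varepsilon=0$, and that $(y_1,y_2)\neq(0,0)$ at $P$ if $\varepsilon=1$. Then $P$ is a smooth point of $Y_\varepsilon$ and satisfies the hypotheses of Lemma~\ref{lemma:double}.
\end{lemma}

\begin{proof}
The point $P$ is smooth because $g$ and $f$ define smooth hypersurfaces in $\PP^{n-3}$ and $\PP^1$. Put $B=x^2g+\varepsilon f$, and let $(\bar x,\bar y,\bar u)\in\C^{n+1}$ represent $\pi(P)$. Let $\Pi$ be a hyperplane through this point, and let $T$ be its pull-back. The restriction $B|_\Pi$ is not a square. This follows from Lemma~\ref{lemma:square} unless $\Pi=\{x=0\}$, and in that case $\varepsilon=1$ and $B|_\Pi=f$. So $T$ is integral.

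The divisor $T$ is smooth at $P$ unless $B$ vanishes at $\pi(P)$ and $\Pi$ is the tangent hyperplane of $\{B=0\}$ there. Assume that this is the case.

If $\bar x=0$, then $\Pi$ is given by a linear factor of $f$, and $T=\{z^2=x^2g\}$. So $T$ has a normal crossing point or a pinch point at $P$, and $(Y_\varepsilon,T)$ is log canonical there.

If $\bar x\ne0$, we claim that $B|_\Pi$ has multiplicity $2$ at $\pi(P)$. If $g(\bar u)=0$, restrict $B$ to the affine subspace $\{x=\bar x,\,y=\bar y\}$, where it equals $\bar x^2g$, and use (i). If $g(\bar u)\neq0$, restrict it to the affine plane of points $(s\bar x,\bar y,t\bar u)$. There it equals $\bar x^2g(\bar u)(s^2t^{2n-2}-1)$, and $(1,1)$ is not a flex of the curve $s^2t^{2n-2}=1$. This proves the claim. Hence $T$ cuts a general smooth surface germ through $P$ in a node, and $(Y_\varepsilon,T)$ is log canonical at $P$ by inversion of adjunction.
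\end{proof}

\begin{proposition}
\label{proposition:Lambda}
Let $E$ be a divisor over $X$ whose center lies in $\Lambda$. Then
$$
\ord_E(D)\leqslant\frac n2A_X(E),\qquad\text{and}\qquad\ord_E(M)\leqslant N\big(A_X(E)-1\big)
$$
for every $M\in|NH|$ that does not contain $D$.
\end{proposition}

\begin{proof}
We may assume that $u_0$ does not vanish identically on the center of $E$, and we work in the chart $u_0=1$. Put
$$
k=\min\big\{\ord_E(x),\ord_E(y_1),\ord_E(y_2)\big\}\geqslant1,\qquad m=\min\big\{\ord_E(x),nk\big\}.
$$
The equation of $X$ gives $\ord_E(z)\geqslant m$. Let $t$ be the coordinate on $\A^1$. The substitution
$$
x=t^mx',\qquad y_1=t^ky_1',\qquad y_2=t^ky_2',\qquad z=t^mz'
$$
defines a birational map from $X\times\A^1$ to the hypersurface
$$
\mathcal X=\big\{z'^2=x'^2g+t^{2(nk-m)}f(y_1',y_2')+t^{2(n-1)m}x'^{2n}\big\}.
$$
The fibre $Y=\{t=0\}$ of $\mathcal X$ is a chart of $Y_0$ if $m<nk$, and of $Y_1$ if $m=nk$.

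Let $\widetilde E$ be the divisor over $X\times\A^1$ obtained by blowing up $E\times\{0\}$. Its valuation extends $\ord_E$, and
$$
\ord_{\widetilde E}(t)=1,\qquad A_{X\times\A^1}(\widetilde E)=A_X(E)+1.
$$
All coordinates of $\mathcal X$ have non-negative order along $\widetilde E$, so $\widetilde E$ has a center on $\mathcal X$, contained in $Y$. Let $P$ be a general point of this center. If $m<nk$, then $x'\neq0$ at $P$. If $m=nk$, then $\ord_E(x)>k$, so $(y_1',y_2')\ne(0,0)$ at $P$. By Lemma~\ref{lemma:central-fibre}, both $Y$ and $\mathcal X$ are smooth at $P$.

Comparing the generator
$$
\frac{dt\wedge dx\wedge dy_1\wedge dy_2\wedge du_1\wedge\cdots\wedge du_{n-3}}{z}
$$
of the canonical sheaf of $X\times\A^1$ with the corresponding generator on $\mathcal X$, we find that their ratio is $t^{2k}$. Therefore
$$
A_{\mathcal X}(\widetilde E)=A_X(E)+1-2k.
$$

Let $M\in|NH|$ be arbitrary, with equation $h$ of degree at most $1$ in $z$. Give $x,y_i,u_i,z$ the weights $m,k,0,m$, and let $\gamma$ be the smallest weight of a monomial of $h$. Then $h=t^\gamma h'$, where $h'|_Y$ is a non-zero section of $NH$ on $Y_\varepsilon$. By Lemmas~\ref{lemma:central-fibre} and~\ref{lemma:double} and inversion of adjunction, the pair $(\mathcal X,Y+\frac1N\{h'=0\})$ is log canonical at $P$. Testing this on $\widetilde E$ gives
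\begin{equation}
\label{equation:degeneration}
0\leqslant\frac{\ord_E(M)-\gamma}{N}\leqslant A_X(E)-2k.
\end{equation}

If $M$ does not contain $D$, then some monomial of $h$ does not involve $x$. Since $\deg(z)=n$ and $m\leqslant nk$, this gives $\gamma\leqslant Nk$. Hence $\ord_E(M)\leqslant N(A_X(E)-k)\leqslant N(A_X(E)-1)$.

If $M=D$, then $N=1$ and $\gamma=m\leqslant nk$. So \eqref{equation:degeneration} gives $2k\leqslant A_X(E)$ and
$$
\ord_E(D)\leqslant A_X(E)+(n-2)k\leqslant\frac n2A_X(E).\qedhere
$$
\end{proof}

By Lemmas~\ref{lemma:NF} and~\ref{lemma:smooth-locus} and Proposition~\ref{proposition:Lambda}, the variety $X$ is terminal and birationally super-rigid.

Let $M\in|NH|$ be a prime divisor. Its multiplicity at a smooth point of $X$ is at most $2N$ by \eqref{equation:mult-degree}, so $(X,\frac1{2N}M)$ is log canonical on $X\setminus\Lambda$. Together with Proposition~\ref{proposition:Lambda} and convexity, this gives $\alpha(X)\geqslant\frac2n$.

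Conversely, apply Lemma~\ref{lemma:weights} in the chart $u_0=1$, giving $x,y_1,y_2,z$ the weights $n,1,1,n$ and the other coordinates weight $0$, with $w=2n$. We get $\lct(X,D)\leqslant\frac2n$. Thus $\alpha(X)=\frac2n$, and Theorem~\ref{theorem:double} is proved.

\end{document}
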